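\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\II}{\mathrm{I\kern-1ptI}}
\newcommand{\half}{\tfrac12}
\newcommand{\val}{\operatorname{val}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Area}{\operatorname{Area}}
\DeclareMathOperator*{\mean}{mean}

\begin{document}

\title{The least Willmore energy of a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every genus $g\geq2$ and every codimension, how much
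Willmore energy is needed to realise all conformal structures by
branched immersions: the optimal bound is
$4\pi\lfloor(g+3)/2\rfloor$, the energy of a branched cover of the
round sphere of generic gonality.  More generally, Riemann's count of
the moduli of $d$-sheeted covers holds, at infinity in moduli space,
for surfaces whose energy stays below $4\pi(d+1)$.  In contrast, the
least energy of a random Riemann surface of large genus, taken over
all codimensions, is asymptotic to $\pi g/2$, and no fixed
codimension achieves this value.
\end{abstract}
\maketitle

\section*{Introduction}

Every compact Riemann surface $X$ can be conformally embedded in
$\R^3$ \cite{Gar61}.  To single out a best shape for $X$, one
minimises the M\"obius invariant Willmore energy $W=\int|H|^2\,dA$
among conformal immersions into $\R^n$ or, equivalently, $S^n$.  The
critical points of this problem are the \emph{constrained Willmore
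surfaces} \cite{BohPetPin08}, and minimisers exist once branch points
are allowed \cite{KuwLi12,KuwSch13,Riv14}.  We write $\omega_n(X)$
for the infimum and set $\omega_\infty(X)=\inf_n\omega_n(X)$.

Constrained Willmore surfaces form an integrable system.  Bohle
\cite{Boh10} used this to describe all such tori in $S^4$, while
Burstall--Quintino \cite{BurQui14} constructed dressing
transformations in arbitrary codimension.  These fix the conformal
structure and alter the Willmore density by an exact form.  Thus the
conformal class and the energy are basic invariants of the theory,
and two questions arise.  How much energy does a conformal class
require?  Does high codimension help?

Most of what is known concerns tori: see \cite{MarNev14,NiWan26} for
the absolute minimum, \cite{NdiSch14,HelNdi21} for minimisers near
the square class and \cite{HelPed17} for a conjectural picture.  For
a general surface of genus $g\geq2$, one has
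\begin{equation*}
2\pi(g-1)\lambda_1(X)\leq\omega_n(X)\leq
4\pi\Bigl\lfloor\frac{g+3}{2}\Bigr\rfloor .
\end{equation*}
The lower bound, in which $\lambda_1$ is the first eigenvalue of the
hyperbolic metric, is due to Li--Yau \cite{LiYau82}.  The upper bound
comes from presenting $X$ as a branched cover of a round sphere.  For
large $g$, they are at best of size $\pi g/2$ and $2\pi g$.  At
infinity in moduli space, Kuwert--Li \cite{KuwLi12} and Rivi\`ere
\cite{Riv13} proved the asymptotic lower bound $8\pi$.  The bubbling
that takes place there is studied by Chen--Li \cite{CheLi14} and, at
energy $8\pi$, by Scharrer--Schlierf--West \cite{SchSchWes26}.

We show that both displayed bounds are optimal, in different parts of
moduli space.  Our main result (Theorem~\ref{th:sup}) is that
\begin{equation*}
\sup_{X\text{ of genus }g}\omega_n(X)
=4\pi\Bigl\lfloor\frac{g+3}{2}\Bigr\rfloor
\qquad\text{for all $g\geq2$ and $3\leq n\leq\infty$.}
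\end{equation*}
Indeed, $\omega_n$ tends to this value whenever the curves of a pants
decomposition are pinched at generic, comparable rates.  For maps
into a $2$-sphere, this reduces to the classical formula for the
gonality of a general curve.  That formula rests on Riemann's count:
$d$-sheeted covers depend on only $2g+2d-5$ parameters.  Surfaces of
bounded energy depend on infinitely many parameters.  Nevertheless,
we prove that the rates at which they can degenerate, with limiting
energy less than $4\pi(d+1)$, lie in finitely many linear spaces of
dimension at most $2g+2d-5$ (Theorem~\ref{th:count}).  We also find
conformal classes which need about twice as much energy, namely
$4\pi(g+1)$ in the limit, to be embedded in $\R^3$
(Theorem~\ref{th:emb}).

The idea is that, seen on a logarithmic scale, a degenerating
sequence of surfaces behaves like a sequence of meromorphic
functions.  It yields a map from a metric graph to a tree which has
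integer slopes and satisfies the Riemann--Hurwitz inequalities, with
degree bounded by $W/4\pi$.  Our model is the specialisation of
linear systems from curves to graphs \cite{Bak08}, and the final
parameter count is a version of that of Cools--Draisma
\cite{CooDra18} for tropical morphisms.  Our contribution is to
derive this structure from an energy bound alone, uniformly in the
codimension.

Typical Riemann surfaces behave differently.  We prove
(Theorem~\ref{th:random}) that
\begin{equation*}
\omega_\infty(X)/g\to\pi/2
\end{equation*}
in Weil--Petersson probability as $g\to\infty$.  This value is
approached arbitrarily well in codimension independent of $g$, but is
missed by a definite amount in any fixed codimension.  The lower
bound here combines the Li--Yau inequality with the spectral gap of
Anantharaman--Monk \cite{AnaMon25}.  For the upper bound, we use the
equivariant maps of the hyperbolic plane into a Hilbert sphere that
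appear in the work of Besson--Courtois--Gallot \cite{BesCouGal91} and
Song \cite{Son24}, and turn them into conformal immersions of $X$
itself.  As a by-product, we see that the Li--Yau method, applied to
any conformal metric, gives asymptotically at most a quarter of our
main bound (Proposition~\ref{th:eig}).

All these results concern the value of the infimum.  We do not
identify the minimiser in an individual conformal class.

\section{Conformal immersions and Willmore energy}

\subsection{Branched conformal immersions}

Let $X$ be a compact Riemann surface of genus $g\geq2$.

\begin{defn}
A \emph{branched conformal immersion} is a continuous map
$F:X\to\R^n$ which, off a finite set, is a smooth conformal immersion
with finite area and square integrable second fundamental form $\II$.
Its \emph{Willmore energy} is $W(F)=\int|H|^2\,dA$, where
$H=\half\operatorname{trace}\II$.  The infimum of $W$ over such maps
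is $\omega_n(X)$.
\end{defn}

For unbranched $F$, the functional used in \cite{BurQui14} is
$W(F)+4\pi(g-1)$.

\begin{convention}
For a conformal metric $\gamma$, we write $\Delta_\gamma$ for its
Laplacian.  The measure $\Delta v:=(\Delta_\gamma v)\,dA_\gamma$ does
not depend on $\gamma$.  We denote its total variation by
$\|\Delta v\|$.
\end{convention}

Write $(dF,dF)=e^{2u}\gamma$ and let $K$ be the Gauss curvature of
this metric.  Then
\begin{equation}\label{eq:density}
|H|^2dA=\tfrac14e^{-2u}|\Delta_\gamma F|^2dA_\gamma .
\end{equation}
According to \cite{MulSve95} and \cite[Theorem~3.1]{KuwLi12}, we have
$F\in W^{2,2}\cap W^{1,\infty}$, $u\in W^{1,1}$ and
\begin{equation*}
\Delta u=K_\gamma dA_\gamma-K\,dA+2\pi\sum_pb_p\delta_p,
\end{equation*}
with integer branching orders $b_p\geq0$.  In particular,
$\int K\,dA=2\pi(2-2g+\sum b_p)$.  Since $K\leq|H|^2$ and
$2|K|\leq|\II|^2=4|H|^2-2K$, we conclude that
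\begin{equation}\label{eq:bounds}
\int|\II|^2dA+\|\Delta u\|\leq c(g,W(F))+\int|K_\gamma|\,dA_\gamma .
\end{equation}

\begin{prop}\label{th:upper}
We have $\omega_3(X)\leq4\pi\lfloor(g+3)/2\rfloor$.  The same bound
holds for the infimum of $W$ over smooth conformal embeddings
$X\to\R^6$.
\end{prop}
\begin{proof}
There is a holomorphic map $F:X\to S^2\subset\R^3$ of positive degree
at most $\lfloor(g+3)/2\rfloor$ \cite{KleLak72}, and
$W(F)=4\pi\deg F$.  Let $G:X\to\R^3$ be a smooth conformal embedding
\cite{Gar61}.  Then $(F,\epsilon G)$ is a conformal embedding.  By
\eqref{eq:density}, its Willmore density is a weighted mean of those
of $F$ and $G$, and it tends to that of $F$ almost everywhere as
$\epsilon\to0$.  Now apply dominated convergence.
\end{proof}

\subsection{Distance functions}

For a meromorphic function $f$, the Laplacian of $\log|f-p|$ is
controlled by the degree.  The computation behind the Li--Yau
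multiplicity bound provides a substitute.

\begin{lemma}\label{th:dist}
Let $p\notin F(X)$ and set $v=\log|F-p|$ and
$q=(F-p)^\perp/|F-p|^2$.  Then
\begin{subequations}
\begin{gather}
\Delta v\geq-\half|H|^2dA,\qquad\|\Delta v\|\leq W(F),\label{eq:sub}\\
|F-p|^{-2}=|\nabla v|^2+|q|^2,\qquad\int|q|^2dA\leq W(F),\label{eq:grad}
\end{gather}
\end{subequations}
where the gradient is that of the induced metric.
\end{lemma}
\begin{proof}
Since $\Delta F=2H\,dA$, we have
$\Delta v=\half(|H+2q|^2-|H|^2)\,dA$.  This holds across the branch
points because $v\in W^{2,2}$.  Integration gives
$\|H+2q\|_{L^2}=\|H\|_{L^2}$ and all three inequalities follow.  The
remaining identity is the splitting of $F-p$ into tangent and normal
parts.
\end{proof}

A bound on the Laplacian gives a local gradient bound, however
degenerate $X$ may be (cf.\ \cite{LauRiv18}).  We prove this by the
truncation method of \cite{BocGal89}.

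\begin{lemma}\label{th:gradient}
There is a universal constant $c$ such that, for $v\in W^{1,1}(X)$
with $\|\Delta v\|\leq M$ and any conformally embedded unit disc
$\D\subset X$, we have $\int_\D|\nabla v|\leq cM$ in the Euclidean
metric of $\D$.
\end{lemma}
\begin{proof}
After smoothing by the heat flow, we may assume that $v$ is smooth.
We may also take it to have median zero on $\D$.  Let $v_t$ be its
truncation at $\pm t$.  Then
$\int_X|\nabla v_t|^2=-\int v_t\,\Delta v\leq Mt$, so the
Sobolev--Poincar\'e inequality gives $\int_\D v_t^4\leq cM^2t^2$.
Hence $\{|v|\geq t\}\cap\D$ has area at most $cM^2/t^2$.  By
Cauchy--Schwarz, the set $\{|v|<M\}$ contributes at most $cM$ to
$\int_\D|\nabla v|$, and $\{2^jM\leq|v|<2^{j+1}M\}$ contributes at
most $cM2^{-j/2}$.  Sum over $j\geq0$.
\end{proof}

\subsection{Pairs of pants}

We need to round up the inequality $|H|^2\geq K$.  The reason that
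this is possible is that odd total curvature forces the normal bundle
to have curvature, which costs energy by Wintgen's inequality
\cite{Win79}.  Spinors give an argument that is uniform in the
codimension.

\begin{lemma}\label{th:spin}
Let $P_k\to\R^{n_k}$ be immersions of compact pairs of pants with
\begin{equation*}
\int_{\partial P_k}|\II|\to0,\qquad\int_{P_k}K\,dA\to2\pi j,
\end{equation*}
where $j\in\Z$ and the first integral is by arc length.  Then
$\liminf\int_{P_k}|H|^2dA\geq4\pi\lceil j/2\rceil$.
\end{lemma}
\begin{proof}
Only odd $j$ needs an argument.  Let $S$ be a Hermitian Clifford
module for $\R^{n_k}$.  With $e_1,e_2$ an oriented orthonormal
tangent frame, the Clifford product $J=e_1e_2$ is independent of the
frame and $J^2=-1$.  Let $\Pi=\half(1-iJ)$ be the orthogonal
projection onto its $i$-eigenbundle $S^+\leq P_k\times S$, and give
$S^+$ the connection $\Pi\circ d$.

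Put $A=\II_{11}$, $B=\II_{12}$ and $C=\II_{22}$.  Then
$d_{e_1}J=Ae_2-Be_1$ and $d_{e_2}J=Be_2-Ce_1$, so the curvature of
$S^+$, evaluated on $e_1,e_2$, is
\begin{equation*}
-\tfrac14[d_{e_1}J,d_{e_2}J]=-\tfrac i2K+\Omega,\qquad
\Omega=-\tfrac14[A-C,B].
\end{equation*}
In operator norm,
\begin{equation*}
\|\Omega\|\leq\half|A-C||B|
\leq\half\bigl(\tfrac14|A-C|^2+|B|^2\bigr)=\half(|H|^2-K).
\end{equation*}

A section $\psi$ of $S^+$ which is parallel along a curve satisfies
$\psi'=\Pi'\psi$, and $\|\Pi'\|\leq|\II|$ at unit speed.  Thus the
holonomies around the three boundary curves are $1+o(1)$ in operator
norm.  Cut $P_k$ along two arcs to get a disc.  The holonomy around
this disc is a product of conjugates of those three, and so is also
$1+o(1)$.

On the disc, add a scalar connection form to remove the term
$-\frac i2K$ from the curvature.  Since $j$ is odd, the holonomy
becomes $-1+o(1)$.  Sweeping out the disc by based loops joins this
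holonomy to $1$ by a path of unitary maps of length at most
$\int\|\Omega\|\,dA$.  Such a path moves a unit vector almost to its
antipode, whence $\half\int(|H|^2-K)\,dA\geq\pi-o(1)$.
\end{proof}

\section{Degenerating Riemann surfaces}

\subsection{Metric graphs}

Fix a pants decomposition of the closed surface of genus $g$.  Its
dual graph $\Gamma$ is connected and trivalent, with $2g-2$ vertices
and $3g-3$ edges.  Let $X_k$ be hyperbolic surfaces on which the
lengths of all the pants geodesics tend to zero.  The twists are
arbitrary.

The standard collar \cite[Chapter~4]{Bus92} of a short geodesic of
length $l$ is conformal to a flat cylinder of circumference $2\pi$
and length $2\pi^2/l+O(1)$.  We shorten it by $1$ at each end.  This
gives, for each edge $e$, a \emph{collar}
$[0,L_{e,k}]\times\R/2\pi\Z\subset X_k$ with coordinates
$(s,\theta)$.  The complementary pieces converge smoothly to compact
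parts of thrice-punctured spheres.  We can therefore choose conformal
metrics $\gamma_k$ of uniformly bounded geometry which equal
$ds^2+d\theta^2$ on the collars and give the other pieces bounded
diameter.  In particular, $\int|K_{\gamma_k}|\,dA_{\gamma_k}$ is
bounded in terms of $g$.

\begin{defn}
Say that $X_k$ \emph{degenerates in the direction}
$a\in(0,\infty)^{3g-3}$ if there are $t_k\to\infty$ with
$L_{e,k}/t_k\to a_e$ for each edge $e$.
\end{defn}

Fenchel--Nielsen coordinates show that every direction occurs.  Give
$e$ the length $a_e$, and let $\pi_k:X_k\to\Gamma$ be the map which is
affine in $s$ on each collar and collapses the other pieces to the
vertices.

\begin{notation}
For $x\in\Gamma$, let $C_k(x)$ be the circle $\pi_k^{-1}(x)$ or, if
$x$ is a vertex, one of the boundary circles of $\pi_k^{-1}(x)$.  For
a function $v$ on $X_k$, we write $\bar v$ for its mean over $\theta$
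on the collars and $\bar v(x)$ for its mean over $C_k(x)$.
\end{notation}

Suppose that $\|\Delta v\|\leq M$.  Apply Lemma~\ref{th:gradient}
along a chain of overlapping discs, together with the Poincar\'e and
trace inequalities.  This gives
\begin{equation}\label{eq:osc}
\mean_{C_k(x)}|v-\bar v(y)|\leq
cM\bigl(1+t_k\operatorname{dist}(x,y)\bigr),
\end{equation}
for all $x,y\in\Gamma$.  Here and below, $c$ is independent of $k$.

For the rest of this section, $X_k$ degenerates in the direction $a$
and $F_k:X_k\to\R^{n_k}$ are branched conformal immersions with
\begin{equation*}
W(F_k)\to4\pi\Theta<\infty.
\end{equation*}
We do not assume that $n_k$ is bounded, and we pass to subsequences
freely.  In particular, we may suppose that there is a measure $\mu$
on $\Gamma$, of mass $\Theta$, with
\begin{equation*}
\frac1{4\pi}(\pi_k)_*\bigl(|H|^2dA\bigr)\rightharpoonup\mu.
\end{equation*}

\subsection{The conformal factor}

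Write $(dF_k,dF_k)=e^{2u_k}\gamma_k$ and scale $F_k$ so that
$\bar u_k$ vanishes at some fixed point of $\Gamma$.  By
\eqref{eq:bounds} and \eqref{eq:osc}, we may assume that
$\bar u_k/t_k$ converges uniformly to a Lipschitz function
$U:\Gamma\to\R$.

On a collar, $2\pi\,\partial_s^2\bar u_k$ is the push-forward of
$\Delta u_k$.  Together with Lemma~\ref{th:gradient}, this bounds
$\partial_s\bar u_k$ and its total variation in terms of $g$ and an
upper bound for $\Theta$.  By Helly's theorem, $U'$ has bounded
variation, obeys the same bounds, and is the limit of
$\partial_s\bar u_k$ almost everywhere.

\begin{lemma}\label{th:modes}
On each collar,
$\int|\nabla(u_k-\bar u_k)|\,ds\,d\theta\leq c$.
\end{lemma}
\begin{proof}
Set $w=\chi(s)(u_k-\bar u_k)$, where $\chi$ is a cut-off equal to $1$
except within distance $1$ of the ends.  On those end cylinders,
$u_k-\bar u_k$ is bounded in $W^{1,1}$ by Lemma~\ref{th:gradient}.
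Thus $w$ is compactly supported on the infinite cylinder, has mean
zero on each circle and satisfies $\|\Delta w\|\leq c$.  It is
therefore the convolution of $\Delta w$ with
$\frac1{2\pi}\log|1-e^{-|s|+i\theta}|$.  This kernel has integrable
gradient and the result follows.
\end{proof}

For $x$ not a vertex, set
\begin{equation*}
\delta_k(x)=\int_{C_k(x)}
\bigl(|\nabla(u_k-\bar u_k)|+e^{u_k}|\II|\bigr)\,d\theta .
\end{equation*}
Lemma~\ref{th:modes}, \eqref{eq:bounds} and Cauchy--Schwarz give
$\int_\Gamma\delta_k=O(t_k^{-1/2})$.  Along a subsequence, almost
every $x$ is therefore \emph{good}, in the following sense: no
$C_k(x)$ meets the finite singular set of $F_k$, $\delta_k(x)\to0$
and $\partial_s\bar u_k\to U'(x)$ on $C_k(x)$.

The next result is a form of the familiar fact that necks look like
multiply covered planes (cf.\ \cite{KuwLi12,CheLi14}).

\begin{prop}\label{th:slopes}
$U$ is piecewise linear, with finitely many pieces, and its slopes
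are non-zero integers.
\end{prop}
\begin{proof}
Let $x$ be good and $m=U'(x)$.  Set $e_1=e^{-u_k}\partial_sF_k$,
$e_2=e^{-u_k}\partial_\theta F_k$ and $\zeta=e_1+ie_2$.  Then
\begin{equation}\label{eq:frame}
\partial_\theta\zeta=-i(\partial_su_k)\zeta+O(e^{u_k}|\II|),\qquad
\partial_s\zeta=i(\partial_\theta u_k)\zeta+O(e^{u_k}|\II|).
\end{equation}
On $C_k(x)$, the total variation of $e^{im\theta}\zeta$ over
$[0,2\pi]$ thus tends to zero.  Since $\zeta$ is periodic and
$|\zeta|=\sqrt2$, we get $m\in\Z$.  If $m=0$, then $e_2$ is almost
constant on $C_k(x)$, which contradicts
$\int e^{u_k}e_2\,d\theta=0$.  Finally, an integer-valued function of
bounded variation has finitely many jumps.
\end{proof}

\subsection{A map to a tree}

The function $U$ records the sizes of the curves $F_k(C_k(x))$.  We
now record their mutual distances.  With
$\epsilon_k=\exp(\min\bar u_k)>0$, set
\begin{gather*}
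\ell_k(z,w)=\half\log\bigl(|F_k(z)-F_k(w)|^2+\epsilon_k^2\bigr),\\
E_k(x,y)=\mean_{C_k(x)\times C_k(y)}\ell_k .
\end{gather*}
Note that $\ell_k(\cdot,w)$ is the logarithm of the distance to
$(F_k(w),\epsilon_k)\in\R^{n_k+1}$, so Lemma~\ref{th:dist} applies to
it.

\begin{prop}\label{th:ultra}
Along a subsequence, $E_k/t_k$ converges uniformly to a symmetric
Lipschitz function $E$ on $\Gamma\times\Gamma$ with
\begin{subequations}
\begin{gather}
E(x,y)\geq E(x,x)=U(x),\label{eq:diag}\\
E(x,x'')\leq\max\{E(x,x'),E(x',x'')\}.\label{eq:ultra}
\end{gather}
\end{subequations}
\end{prop}
\begin{proof}
Let $Z$ be a cylinder of length $1$ in a collar, containing $C_k(x)$,
and let $v=\ell_k(\cdot,w)$.  In the flat metric of $Z$,
\eqref{eq:grad} gives $e^{u_k-v}\leq|\nabla v|+e^{u_k}|q|$.  Thus
$\int_Ze^{u_k-v}\leq c$, by Lemmas \ref{th:dist} and
\ref{th:gradient}.  Jensen's inequality and \eqref{eq:osc} yield
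$\bar v(x)\geq\bar u_k(x)-c$, whence
\begin{equation*}
E_k(x,y)\geq\bar u_k(x)-c.
\end{equation*}
If $x$ is good, then $F_k(C_k(x))$ has length at most
$2\pi e^{\bar u_k(x)+\delta_k(x)}$, so that
$E_k(x,x)\leq\bar u_k(x)+c$ for large $k$.  Now \eqref{eq:osc}, used
in each variable, gives a subsequence with a uniform Lipschitz limit.
Since good points are dense, \eqref{eq:diag} follows.

Two further applications of \eqref{eq:osc} show that the mean of
$|\ell_k-E_k(x,y)|$ over $C_k(x)\times C_k(y)$ is at most $c$.
Meanwhile, the triangle inequality gives
\begin{equation*}
\ell_k(z,z'')\leq\log2+\max\{\ell_k(z,z'),\ell_k(z',z'')\}.
\end{equation*}
Average this over $C_k(x)\times C_k(x')\times C_k(x'')$ and divide by
$t_k$ to get \eqref{eq:ultra}.
\end{proof}

Such a kernel defines a tree in the same way as an ultrametric does.
Take a vertical ray $\{x\}\times[U(x),\infty)$ for each $x\in\Gamma$,
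and identify $(x,h)$ with $(y,h)$ whenever $h\geq E(x,y)$.  By
Proposition~\ref{th:ultra}, this is an equivalence relation, and the
quotient is a real tree in which the rays of $x$ and $y$ merge at
height $E(x,y)$.  Each point of it has exactly one upward direction.
Define
\begin{equation*}
\phi(x)=(x,U(x)),\qquad T=\phi(\Gamma).
\end{equation*}

Subdivide an arc from $x$ to $y$ finely, and use \eqref{eq:ultra} and
the continuity of $E$.  This shows that $E(x,y)$ is at most the
maximum of $U$ on the arc.  If $U$ is monotone there, then
$E(x,y)=\max\{U(x),U(y)\}$.  We conclude that $\phi$ maps an arc on
which $U$ has slope $m$ onto a vertical segment, multiplying lengths
by $|m|$.  In particular, $T$ is a finite metric tree which is not a
point.

\subsection{The Riemann--Hurwitz inequalities}

A point $x\in\Gamma$ has $\val(x)\in\{2,3\}$ outgoing half-edges $h$.
Each has an outgoing slope $m_h$ of $U$, and is sent by $\phi$ to a
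direction in $T$ at $\phi(x)$.  We define integers
\begin{equation*}
D(x)=\lfloor\mu(\{x\})\rfloor,\qquad
N(x)=D(x)+\sum_{m_h>0}m_h,
\end{equation*}
and set $\deg D=\sum_xD(x)$.  Thus
\begin{equation}\label{eq:deg}
\deg D\leq\Theta.
\end{equation}
The number $N(x)$ serves as the local degree of $\phi$:

\begin{lemma}\label{th:local}
For each direction at $\phi(x)$, the sum of $|m_h|$ over the
half-edges at $x$ sent to that direction is at most $N(x)$.
\end{lemma}
\begin{proof}
This is clear for the upward direction.  So fix a downward direction
for which the sum $\sigma$ is non-zero.  Choose $y$ close to $x$ on a
half-edge sent to it, and set $f=E(\cdot,y)$.  Near $x$, we have
$f=U$ on the half-edges sent upward or to the chosen direction, while
$f$ is constant on the others.  The outgoing slopes of $f$ at $x$
therefore have sum $\sum_{m_h>0}m_h-\sigma$.

Let $v_k$ be the mean of $\ell_k(\cdot,w)$ over $w\in C_k(y)$, so
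that $\bar v_k/t_k\to f$.  For small $\rho>0$, put
$\tau=\max\{0,1-\operatorname{dist}(x,\cdot)/\rho\}$.  Integration by
parts turns $\frac1{2\pi}\int(\tau\circ\pi_k)\,\Delta v_k$ into the
sum of the difference quotients of $\bar v_k$ along the half-edges.
This tends to the sum of the slopes of $f$.  On the other hand,
\eqref{eq:sub} shows that the limit is at least $-\int\tau\,d\mu$.
Letting $\rho\to0$, we get
\begin{equation*}
\sigma-\sum_{m_h>0}m_h\leq\mu(\{x\}),
\end{equation*}
and the left side is an integer.
\end{proof}

Now define the \emph{ramification} of $\phi$ at $x$ by
\begin{equation}\label{eq:r}
r(x)=2N(x)-2-\sum_h(|m_h|-1)=2D(x)+\val(x)-2+\sum_hm_h .
\end{equation}
It vanishes at all but finitely many points.  When we sum the second
expression over $x$, the slopes cancel in pairs and we are left with
\begin{equation}\label{eq:RH}
\sum_xr(x)=2g-2+2\deg D.
\end{equation}

\begin{prop}\label{th:RH}
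Let $\nu(x)$ be the number of directions at $\phi(x)$ to which the
half-edges at $x$ are sent.  Then:
\begin{enumerate}
\item\label{i:pos} $r(x)\geq0$ for all $x$.
\item\label{i:leaf} If $\nu(x)=1$, then $r(x)\geq2$.
\item\label{i:vertex} If $x$ is a vertex and $r(x)=0$, then
$\nu(x)=3$.
\item\label{i:edge} If $x$ is not a vertex and $r(x)=0$, then
$\nu(x)=2$ and the two values of $|m_h|$ agree.
\end{enumerate}
\end{prop}
\begin{proof}
We have $r(x)=2N(x)-\sum|m_h|+\val(x)-2$, while
$\sum|m_h|\leq\nu(x)N(x)$ by Lemma~\ref{th:local}.  If $\nu(x)=1$,
this gives $r(x)\geq\sum|m_h|\geq2$.  If $\nu(x)=2$, it gives
$r(x)\geq\val(x)-2$, with equality only if both directions receive
the weight $N(x)$.  It remains only to prove (\ref{i:pos}) at a
vertex $x$.

Set $j=-1-\sum m_h$, so that $r(x)=2D(x)-j$.  Choose a good point
close to $x$ on each half-edge.  These points bound a closed
neighbourhood $Y$ of $x$, and $P_k=\pi_k^{-1}(Y)$ is a pair of pants.
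We may assume that the total branching order $b$ of $F_k$ on $P_k$ is
independent of $k$.  Gauss--Bonnet gives
\begin{equation*}
\int_{P_k}K\,dA\to2\pi(j+b).
\end{equation*}
If $b\geq1$, then $|H|^2\geq K$ yields $\mu(Y)\geq\lceil j/2\rceil$.
If $b=0$, Lemma~\ref{th:spin} yields the same.  (At a singular point
of branching order zero, $F_k$ need not be smooth.  There we first
remove a small disc on whose boundary $\int|\II|$ is as small as we
please, which is possible since $\II\in L^2$.  The proof of
Lemma~\ref{th:spin} is unaffected by these extra boundary curves.)
Shrinking $Y$, we get $D(x)\geq\lceil j/2\rceil$, so $r(x)\geq0$.
\end{proof}

\subsection{Counting parameters}

We can now prove the analogue of Riemann's count.

\begin{thm}\label{th:count}
For each $\Gamma$ and each integer $d\geq1$, there is a finite union
$\mathcal{E}_d$ of rational linear subspaces of $\R^{3g-3}$, of
dimension at most $2g+2d-5$, with the following property.  If $X_k$
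degenerates in a direction $a\notin\mathcal{E}_d$, then
\begin{equation*}
\liminf_{k\to\infty}\omega_\infty(X_k)\geq4\pi(d+1).
\end{equation*}
\end{thm}
\begin{proof}
Suppose that the inequality fails for some degeneration in the
direction $a$.  Then there are $F_k$ as above with $\Theta<d+1$, and
so $\deg D\leq d$ by \eqref{eq:deg}.

Let $B\subset T$ consist of the points of valence other than $2$,
together with the points $\phi(x)$ for which $r(x)\geq1$.  Suppose
that $B$ has $p_1$ leaves and $p_2$ points of valence $2$.  A tree
with $p_1$ leaves has at most $p_1-2$ points of valence at least $3$.
Hence $B$ cuts $T$ into at most $2p_1+p_2-3$ segments.

Any preimage of a leaf has $\nu=1$.  By parts (\ref{i:pos}) and
(\ref{i:leaf}) of Proposition~\ref{th:RH}, we therefore have
$2p_1+p_2\leq\sum_xr(x)$.  In view of \eqref{eq:RH}, the number of
segments is at most $2g+2d-5$.

Now cut $\Gamma$ into arcs at its vertices and at the points with
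$r\geq1$.  By part (\ref{i:vertex}), the ends of each arc are sent
into $B$.  By part (\ref{i:edge}), $\phi$ is locally injective along
each arc, with constant integer speed $m$.  Since $T$ is a tree, the
arc is sent to a geodesic, and its length is $1/m$ times a sum of
lengths of distinct segments.

Thus $a$ lies in the image of a rational matrix with at most
$2g+2d-5$ columns.  The speeds and the number of arcs are bounded in
terms of $g$ and $d$, so only finitely many matrices can occur.  Let
$\mathcal{E}_d$ be the union of their images.
\end{proof}

For $d=\lfloor(g+1)/2\rfloor$, we have $2g+2d-5<3g-3$, so that
$\mathcal{E}_d$ lies in finitely many rational hyperplanes.  Together
with Proposition~\ref{th:upper}, this proves our main result:

\begin{thm}\label{th:sup}
Let $g\geq2$ and $3\leq n\leq\infty$.  Then
\begin{equation*}
\sup_{X\text{ of genus }g}\omega_n(X)
=4\pi\Bigl\lfloor\frac{g+3}{2}\Bigr\rfloor .
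\end{equation*}
Moreover, for every pants decomposition, $\omega_n(X_k)$ tends to
this value whenever $X_k$ degenerates in a direction outside a
certain finite union of rational hyperplanes.

For $n\geq6$, both statements also hold for the infimum of $W$ over
smooth conformal embeddings.
\end{thm}

\subsection{Embeddings in codimension $1$}

A neck embedded in $\R^3$ cannot be multiply covered.  This leads to
a larger bound, with no genericity hypothesis on the direction.

\begin{thm}\label{th:emb}
Suppose that $\Gamma$ contains $g$ disjoint cycles, as it does when
$g$ of the pants curves cut off one-holed tori.  Let $X_k$ degenerate
in any direction and let $F_k:X_k\to\R^3$ be smooth conformal
embeddings.  Then $\liminf W(F_k)\geq4\pi(g+1)$.
\end{thm}
\begin{proof}
We may assume that $W(F_k)\to4\pi\Theta<\infty$.  We first show that
each slope $m$ of $U$ is $\pm1$.

Over an interval of slope $m$, the collars have length tending to
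infinity.  By Lemma~\ref{th:modes} and \eqref{eq:bounds}, they contain
cylinders, which we identify with $[-2,2]\times S^1$, on which
$\nabla(u_k-ms)\to0$ in $L^1$ and $\int|\II|^2dA\to0$.  In particular,
$\Delta u_k\to0$ in $L^1$ there.  Rescale so that $u_k-ms$ has mean
zero.  The Brezis--Merle inequality \cite[Theorem~1]{BreMer91} then
bounds $e^{u_k}$ in each $L^p_{\mathrm{loc}}$, for large $k$, and so
$e^{u_k}\to e^{ms}$ in $L^4_{\mathrm{loc}}$.  By \eqref{eq:frame},
$e^{im\theta}\zeta$ subconverges to a constant in $L^1$, and hence in
each $L^p$, $p<\infty$.  It follows that, after Euclidean motions,
\begin{equation*}
F_k\to(m^{-1}e^{m(s+i\theta)},0)\in\C\times\R
\end{equation*}
in $W^{1,3}_{\mathrm{loc}}$, and so locally uniformly.

Choose a round vertical cylinder of radius close to $1/|m|$ and
transverse to $F_k$.  For large $k$, its preimage in
$[-1,1]\times S^1$ is a compact $1$-manifold separating the two ends,
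and so contains an essential simple loop.  The image of this loop is
a simple closed curve on the vertical cylinder with winding number
$\pm m$.  Thus $|m|=1$.

Now \eqref{eq:r} reads $r=2N-2$.  The image of a cycle is a tree with
at least two leaves.  At a point of the cycle over such a leaf, both
half-edges of the cycle are sent to the same direction, so $N\geq2$
by Lemma~\ref{th:local}.  Hence $\sum_xr(x)\geq4g$, and
\eqref{eq:deg} and \eqref{eq:RH} give $\Theta\geq g+1$.
\end{proof}

\section{Large genus}

From now on, $\gamma$ is the hyperbolic metric of $X$.  Its area is
$|X|=4\pi(g-1)$, its first non-zero eigenvalue is $\lambda_1(X)$, and
its injectivity radius $\inj$ is a $1$-Lipschitz function.

The bottom of the spectrum of $-\Delta$ on radial functions on the
hyperbolic plane $H^2$ is $1/4$.  We can therefore choose a smooth
radial function $\varphi$, supported in a disc of some radius $R_0$,
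with $\int\varphi^2=1$ and with
\begin{equation}\label{eq:phi}
\alpha=\half\int|\nabla\varphi|^2,\qquad
\beta=\int|\Delta_\gamma\varphi|^2
\end{equation}
as close as we please to $1/8$ and $1/16$ respectively.  We write
$\varphi(\cdot,w)$ for the copy of $\varphi$ centred at $w$.  By
homogeneity, $z\mapsto\varphi(z,\cdot)\in L^2(H^2)$ induces the
metric $\alpha\gamma$.  Its Willmore density is $\beta/4\alpha$,
which is close to $1/8$.  We shall imitate this map on $X$.

\subsection{Construction of conformal immersions}

Two tools are needed.  The first is \emph{colouring}.  Consider a
direct sum of maps into $\R^N$ in which each support meets at most
$N'$ others.  Sort the summands into $N'+1$ classes with disjoint
supports, and add up those in each class.  This gives a map into
$\R^{N(N'+1)}$ with the same induced metric and the same
$|\Delta_\gamma\,\cdot\,|$.

The second is the isometric embedding theorem of Nash, in the form
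due to G\"unther \cite{Nas56,Gun89}.  Every smooth metric on $S^2$ has
a $C^3$-neighbourhood in which all smooth metrics are induced by
smooth maps, with uniformly bounded $C^2$-norm, into one Euclidean
space.

\begin{lemma}\label{th:nash}
For $s>0$, there are $N_0$, $c_0$ and $\eta_0>0$ with the following
property.  If $X$ has systole at least $s$ and $h$ is a smooth metric
with $\|h-\gamma\|_{C^3}\leq\eta_0$, then there is a smooth map
$\Psi:X\to\R^{N_0}$ with $(d\Psi,d\Psi)=h$ and
$|\Delta_\gamma\Psi|^2\leq c_0$.
\end{lemma}
\begin{proof}
All constants in this proof depend only on $s$.  Cover $X$, with
bounded overlap, by discs $B_i$ of radius $\rho=\min\{s,1\}/5$.  Do
this so that there are functions $\chi_i$, supported in $B_i$ and
bounded in each $C^j$, with $\sum\chi_i^2=1$.  Choose $\sigma>0$ with
$\sigma^{-2}\gamma-\sum d\chi_i^2\geq\gamma$, and set
$h'=\sigma^{-2}h-\sum d\chi_i^2$.

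Identify each concentric disc of radius $2\rho$ with a fixed
hyperbolic disc, viewed as part of $S^2$.  Extend $h'_{|B_i}$ to
$S^2$ by interpolating with a fixed metric.  When $h=\gamma$, all the
metrics so obtained lie in a $C^\infty$-compact family, which we cover
by finitely many of the neighbourhoods above.  For small $\eta_0$, we
thus get isometric immersions $\psi_i:(B_i,h')\to\R^N$ with uniformly
bounded $C^2$-norm.

After composing with the isometric immersion
$(x_j)\mapsto N^{-1/2}(e^{i\sqrt Nx_j})$, we may assume that
$|\psi_i|=1$.  Then $\bigoplus\sigma\chi_i\psi_i$ induces
$\sigma^2(h'+\sum d\chi_i^2)=h$ and has bounded Laplacian.  Colouring
bounds the dimension.
\end{proof}

\begin{prop}\label{th:construct}
For $s,\epsilon>0$, there are $n$, $R$ and $c$ such that every $X$
with systole at least $s$ has a smooth conformal immersion
$F:X\to\R^n$ with
\begin{equation*}
W(F)\leq(\tfrac18+\epsilon)|X|+c\Area\{\inj<R\}.
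\end{equation*}
\end{prop}
\begin{proof}
Choose $\varphi$ with $\beta/4\alpha<1/8+\epsilon/2$, and then
$\tau>0$ with $\tau(1+c_0)/4\alpha<\epsilon/2$.  Let $\eta>0$ be
small.  Implied constants below depend only on $\varphi$.

Take a maximal $\eta$-separated set $\{w_j\}\subset X$ with Voronoi
cells $Q_j$.  Let $\varphi_j$ be the function on $X$ got by summing
$\varphi(\cdot,w)$ over the lifts $w$ of $w_j$, and set
\begin{equation*}
\Phi=\bigl(\Area(Q_j)^{1/2}\varphi_j\bigr)_j .
\end{equation*}
By colouring, we may take $\Phi$ to have values in a space whose
dimension depends only on $R_0$ and $\eta$.  Where $\inj\geq R_0+1$,
inner products of derivatives of $\Phi$ are Riemann sums for the
corresponding integrals over $H^2$.  There, $\Phi$ is bounded in
$C^4$ and
\begin{equation*}
(d\Phi,d\Phi)=\alpha\gamma+O(\eta)\text{ in $C^3$},\qquad
|\Delta_\gamma\Phi|^2=\beta+O(\eta).
\end{equation*}

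Smooth the function $\min\{1,\eta\max\{0,\inj-R_0-2\}\}$ by a fixed
radial mollifier of radius $1$.  The result $\chi$ vanishes where
$\inj\leq R_0+1$ and equals $1$ where $\inj\geq R:=R_0+3+1/\eta$.
Its derivatives of orders $1$ to $4$ are $O(\eta)$.  Thus, on all of
$X$,
\begin{equation*}
(d(\chi\Phi),d(\chi\Phi))=\alpha\chi^2\gamma+O(\eta)\text{ in $C^3$},
\qquad|\Delta_\gamma(\chi\Phi)|^2=\beta\chi^2+O(\eta).
\end{equation*}
For small enough $\eta$, Lemma~\ref{th:nash} provides $\Psi$ inducing
\begin{equation*}
\gamma+\tau^{-1}\bigl(\alpha\chi^2\gamma-(d(\chi\Phi),d(\chi\Phi))\bigr).
\end{equation*}
Then $F=(\chi\Phi,\sqrt\tau\,\Psi)$ induces
$(\alpha\chi^2+\tau)\gamma$ and so is a conformal immersion.  By
\eqref{eq:density}, for small $\eta$, its Willmore density is at most
\begin{equation*}
\frac{\beta\chi^2+\tau(1+c_0)}{4(\alpha\chi^2+\tau)}.
\end{equation*}
This is at most $1/8+\epsilon$ where $\chi=1$, and at most
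$\beta/4\alpha+(1+c_0)/4$ everywhere.
\end{proof}

\subsection{Lower bounds}

We recall the argument of Li--Yau \cite{LiYau82}.  View a branched
conformal immersion $F$ as a map into the unit sphere $S^n$, and
apply a M\"obius transformation to arrange that
$\int F\,dA_\gamma=0$.  Since area in $S^n$ is bounded by Willmore
energy,
\begin{equation}\label{eq:LY}
\lambda_1(X)|X|\leq\int|dF|^2dA_\gamma\leq2W(F).
\end{equation}
In fixed codimension, this can be improved:

\begin{prop}\label{th:gap}
For each finite $n$, there is $\epsilon_n>0$ such that
$\omega_n(X)\geq(\frac18+\epsilon_n)|X|$ whenever
$\lambda_1(X)\geq\frac14-\epsilon_n$.
\end{prop}
\begin{proof}
If not, there are $X_k$ with $\lambda_1(X_k)\geq1/4-1/k$ and weakly
conformal maps $F_k:X_k\to S^n$, of mean zero, with
$\int|dF_k|^2\leq(1/4+2/k)|X_k|$.  Let $p_j|X_k|$ be the squared norm
of the component of $F_k$ with eigenvalue $\lambda_j$.  Then
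$\sum p_j=1$ and $\sum p_j|\lambda_j-1/4|\leq4/k$.  With $G_k$ the
sum of the components with $\lambda_j\leq1$, it follows that
\begin{equation*}
|\Delta_\gamma G_k+\tfrac14G_k|^2+|F_k-G_k|^2+|d(F_k-G_k)|^2
\end{equation*}
has mean $O(1/k)$ on $X_k$.

Lift to $H^2$ and average over centres to find unit discs on which
the integral of this function tends to zero.  By elliptic estimates,
$G_k$, and so $F_k$, subconverges there in $W^{1,2}_{\mathrm{loc}}$.
The limit $F$ is weakly conformal, with $|F|=1$ and
$\Delta_\gamma F=-F/4$.  Thus $|dF|^2=1/4$, and $F$ is a minimal
immersion into $S^n$ with induced metric $\gamma/8$.  However, Bryant
\cite{Bry85} has shown that $S^n$ contains no minimal surface of
constant negative curvature, even locally.
\end{proof}

\subsection{Random surfaces}

Choose $X$ at random with respect to the normalised Weil--Petersson
volume on the moduli space of genus $g$.  We use three known facts
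about the limit $g\to\infty$:
\begin{enumerate}
\item The probability that the systole is less than $s$ is $O(s^2)$
for small $s$, uniformly in large $g$ \cite{Mir13}.
\item For each $R$, $\Area\{\inj<R\}/g\to0$ in probability
\cite{Mir13,Mon22}.
\item For each $\epsilon>0$, we have $\lambda_1(X)\geq1/4-\epsilon$
with probability tending to $1$ \cite{AnaMon25}.
\end{enumerate}
The first two let us apply Proposition~\ref{th:construct}.  The third
lets us apply \eqref{eq:LY} and Proposition~\ref{th:gap}.  Since
$|X|/8=\pi(g-1)/2$, we conclude:

\begin{thm}\label{th:random}
As $g\to\infty$, $\omega_\infty(X)/g\to\pi/2$ in probability.
Moreover:
\begin{enumerate}
\item For each $\epsilon>0$, there is a finite $n$ such that, for all
large $g$, $\omega_n(X)\leq(\pi/2+\epsilon)g$ with probability at
least $1-\epsilon$.
\item For each finite $n$, there is $c_n>0$ such that
$\omega_n(X)\geq(\pi/2+c_n)g$ with probability tending to $1$.
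\end{enumerate}
\end{thm}

\subsection{Other conformal metrics}

The inequality \eqref{eq:LY} holds with any conformal metric in place
of $\gamma$.  Let $\Lambda_1(g)$ be the supremum of
$\lambda_1\cdot\Area$ over all metrics on the oriented surface of
genus $g$.  Yang--Yau \cite{YanYau80} bounded this by $(4\pi+o(1))g$,
and the best bound known to us, due to Ros \cite{Ros23}, is about
$3.06\pi g$.  Averaging the test functions $\varphi$ gives the sharp
constant.

\begin{prop}\label{th:eig}
$\Lambda_1(g)/g\to\pi$ as $g\to\infty$.
\end{prop}
\begin{proof}
Hyperbolic metrics give the lower bound, by the third fact above (see
also \cite{HidMag23}).  For the upper bound, take a metric of unit
area conformal to $\gamma$, with area measure $\nu$ and first
eigenvalue $\lambda$.  Fix $\epsilon\in(0,1)$ and choose $\varphi$
with $2\alpha\leq1/4+\epsilon$.  All balls below are those of
$\gamma$.

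Suppose first that each ball of radius $R_0$ has $\nu$-measure at
most $\epsilon$.  For $w\in X$, let $f_w\geq0$ be the function whose
square is the sum of $\varphi(\cdot,\tilde w)^2$ over the lifts
$\tilde w$ of $w$.  It is supported in such a ball, so
$(\int f_w\,d\nu)^2\leq\epsilon\int f_w^2\,d\nu$, and hence
\begin{equation*}
\lambda(1-\epsilon)\int f_w^2\,d\nu\leq\int|df_w|^2dA_\gamma .
\end{equation*}
Since $|df_w|^2\leq\sum|d\varphi(\cdot,\tilde w)|^2$, integrating
over $w$ against $dA_\gamma$ gives
$\lambda(1-\epsilon)\leq2\alpha|X|$.

Otherwise, some ball $B$ of radius $1/20$ has $\nu(B)\geq c>0$, where
$c$ depends only on $\epsilon$ and $R_0$.  By the collar theorem, the
concentric ball of radius $1/10$ lies in an embedded disc or annulus.
It therefore has a conformal embedding $\iota$ into $S^2$.  Let $\chi$
be a cut-off, supported in this ball and equal to $1$ on $B$, with
universally bounded Dirichlet energy.  After a M\"obius
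transformation, $\int\chi\iota\,d\nu=0$.  Then
\begin{equation*}
\lambda c\leq\int|d(\chi\iota)|^2\leq8\pi+\int|d\chi|^2,
\end{equation*}
so that $\lambda$ is bounded independently of $g$.

Thus $\limsup\Lambda_1(g)/g\leq\pi(1+4\epsilon)/(1-\epsilon)$, and we
let $\epsilon\to0$.
\end{proof}

In particular, no choice of metric in \eqref{eq:LY} gives a lower
bound for $W$ exceeding $(\pi/2+o(1))g$.  By
Theorem~\ref{th:random}, this is the true value for a typical
surface.  By Theorem~\ref{th:sup}, the most expensive surfaces need
four times as much.

\end{document}
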